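\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\Ex}{\mathbf E}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{Question}{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Torsor structures on infinite spanning forests}
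\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On an infinite Cayley graph, the analogue of a uniform spanning tree is the wired uniform spanning forest, and the analogue of the Picard group is the harmonic model, the compact group of harmonic functions with values in $\R/\Z$. These two dynamical systems are known to have the same entropy in many cases. We prove that they are isomorphic for every finitely generated group which is not virtually trivial, $\Z$ or $\Z^2$. The isomorphism is explicit, and it turns rotor-routing into translation. It follows that every harmonic model of such a group is a factor of a Bernoulli shift, and that it is a Bernoulli shift whenever the Cayley graph has no directed cycle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A finite connected graph has exactly as many spanning trees as its Picard group has elements. The theory of sandpile torsors asks how much structure lies behind this equality. Given a ribbon structure and a base vertex, rotor-routing \cite{HLMPPW} and the Bernardi process \cite{BW} each make the spanning trees into a torsor for the Picard group. Each torsor is independent of the base vertex only in the planar case \cite{CCG,BW}, and Shokrieh--Wright \cite{SW} and Ding \cite{Ding} proved that on a simple nonplanar ribbon graph the two disagree at some vertex. Even in the plane one cannot identify trees with group elements in a way that respects symmetries: a rotation of a cycle fixes the identity of the group, but fixes no spanning tree.

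Both objects have counterparts on the Cayley graph of an infinite group $\Gamma$. Uniform spanning trees of finite pieces, with the exterior collapsed to a base vertex, converge to the \emph{wired uniform spanning forest} \cite{Pem,BLPS}. The Picard group of such a piece is the group of harmonic functions to $\TT=\R/\Z$ vanishing at the base vertex. Its counterpart is the \emph{harmonic model}, the compact group of all harmonic functions $\Gamma\to\TT$ with its Haar measure. The group $\Gamma$ acts on both probability spaces.

The matrix-tree theorem survives as an equality of entropies. Burton and Pemantle \cite{BP} noticed that for $\Z^k$ the entropy of the forest equals that of the harmonic model, computed in \cite{LSW}. Solomyak \cite{Sol} gave a direct proof, and Bowen and Li \cite{BL} established analogous identities for residually finite groups. For $\Z^k$ with $k\geq2$ both systems are Bernoulli \cite{RS,OW}, hence abstractly isomorphic. That argument produces no formula, and it has no counterpart for nonamenable groups, where even a factor of a Bernoulli shift need not be Bernoulli \cite{Popa}. This leaves the infinite version of the question behind the theory of torsors.

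\begin{Question}
Is there a natural $\Gamma$-equivariant isomorphism between the wired uniform spanning forest and the harmonic model?
\end{Question}

We show that there is, on every transient Cayley graph. Once the base vertex is moved to infinity, the rotor-routing torsor acquires an equivariant trivialization, and planarity plays no role. We allow directed Cayley graphs. In the following statement $s_1,\ldots,s_d$ generate $\Gamma$, a forest is recorded as the function $\sigma$ for which $vs_{\sigma(v)}$ is the parent of $v$, and $g$ is the Green function. Full definitions are in Sections \ref{sec:background} and \ref{sec:divisors}.

\begin{Main}\label{thm:main}
Suppose that $\Gamma$ is not virtually trivial, $\Z$ or $\Z^2$. Let $\mu$ be the law of the wired uniform spanning forest, and put $p_i=\mu(\sigma(v)\geq i)$. Then the series
\begin{equation}\label{eq:phi}
\varphi(\sigma)(w)=\sum_{v\in\Gamma}\sum_{i=1}^d\big(\mathbf 1_{\sigma(v)\geq i}-p_i\big)\big(g(v,w)-g(vs_i,w)\big)
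\end{equation}
converges in $L^2(\mu)$, and $\Phi=\varphi\bmod 1$ is a $\Gamma$-equivariant isomorphism of probability spaces from the forest to the harmonic model. It carries the rotor-routing of a chip from $v$ to infinity to translation by $g(v,\cdot)$.
\end{Main}

Thus, up to a null set, the spanning forests form a compact abelian group. In Corollary \ref{cor:bernoulli} we deduce that all these harmonic models are factors of Bernoulli shifts, and that those whose Cayley graph has no directed cycle are Bernoulli shifts. In Proposition \ref{prop:phi} we construct $\Phi$, and in Corollary \ref{cor:haar} we show that it produces Haar measure. The main difficulty is injectivity, which cannot be obtained by counting. It is proved in Section \ref{sec:main}. We close with examples concerning the hypothesis on $\Gamma$ and the choice of ribbon structure. We do not treat groups that are virtually $\Z^2$, and we do not decide whether the forest of an undirected nonamenable Cayley graph is Bernoulli.

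The closest earlier constructions also convolve a symbolic system with a Green function. Schmidt and Verbitskiy \cite{SV} map recurrent sandpiles on $\Z^k$ onto the harmonic model, using summable combinations of translates of $g$. Hayes \cite{Hay} uses square-summable kernels and centered inputs, an idea we borrow, to show that certain harmonic models without directed cycles over left-orderable groups are factors of Bernoulli shifts. Lind and Schmidt \cite{LS} prove injectivity of such a map for a class of expansive algebraic actions; harmonic models are never expansive. For undirected graphs, the results of Section \ref{sec:pasts} \cite{Pem,BLPS,LP} and the invariance of the forest under rotor-routing \cite{Chan} are known. We include proofs because we need the directed case.

\section{Background and terminology}\label{sec:background}

Throughout, $\Gamma$ is a group with identity $o$ which is not virtually trivial, $\Z$ or $\Z^2$, and $s_1,\ldots,s_d$ is a list of nonidentity elements generating it as a group. Repetitions are allowed, and indices are read modulo $d$. The \emph{Cayley graph} $G$ has an arc from $v$ to $vs_i$ for each $v\in\Gamma$ and each $i$. Its \emph{ribbon structure} is the cyclic order of the indices. Paths and cycles are always directed. An undirected Cayley graph is the case in which the list is closed under inversion, with multiplicities. The group acts on $G$, and on functions on $\Gamma$, by left translation. The letters $V$, $K$ and $Z$ denote finite subsets of $\Gamma$, and limits in $V$ or $K$ are taken as the set increases to $\Gamma$.

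\subsection{The Green function}
The Laplacian, its transpose and the energy are
\begin{gather*}
\Delta h(v)=\sum_{i=1}^d\big(h(v)-h(vs_i^{-1})\big),\qquad
Lh(v)=\sum_{i=1}^d\big(h(v)-h(vs_i)\big),\\
\En(h)=\sum_{v\in\Gamma}\sum_{i=1}^d\big(h(v)-h(vs_i)\big)^2 .
\end{gather*}
For finitely supported $h$, expanding the square gives $\En(h)=2\sum_vh(v)Lh(v)$.

The \emph{random walk} moves from $v$ to $vs_i$ with $i$ uniform. Let $d\cdot g_V(v,w)$ be its expected number of visits to $w$, started from $v$, before it leaves $V$. Then $g_V$ vanishes off $V\times V$, and on $V$ we have $Lg_V(\cdot,w)=\delta_w$ and $\Delta g_V(v,\cdot)=\delta_v$. In particular
\begin{equation}\label{eq:energy}
\En(g_V(\cdot,w))=2g_V(w,w).
\end{equation}
By the Markov property, $0\leq g_V(v,w)\leq g_V(w,w)$. The \emph{Green function} $g$ is the increasing limit of the $g_V$. It depends only on $v^{-1}w$.

\begin{Lemma}\label{lem:green}
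The Green function is finite and tends to $0$ as $v^{-1}w\to\infty$. It satisfies $Lg(\cdot,w)=\delta_w$ and $\Delta g(v,\cdot)=\delta_v$. Moreover $g(\cdot,w)$ has finite energy, and $\En(g_V(\cdot,w)-g(\cdot,w))\to0$.
\end{Lemma}

\begin{proof}
By Varopoulos's theorem, the hypothesis on $\Gamma$ says that the undirected graph underlying $G$ is transient. Equivalently, there is a constant $C$ with $\|h\|_\infty^2\leq C\En(h)$ for every finitely supported $h$ (see \cite[Chapter I]{Woe}). Put $h_V=g_V(\cdot,w)$ and $h=g(\cdot,w)$. By \eqref{eq:energy}, $h_V(w)\leq2C$. So $g$ is finite, and the two equations pass to the limit.

The gradients of the $h_V$ are bounded in $\ell^2$, so they converge weakly to the gradient of $h$, and $\En(h)\leq2h(w)$. By Mazur's lemma, suitable convex combinations of the $h_V$ converge to $h$ in energy, and therefore uniformly. Hence $h$ vanishes at infinity.

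For $0<\epsilon<h(w)$ let $\psi(t)=\max(t-\epsilon,0)^2$, so that $\psi\circ h$ is finitely supported. We have $(b-a)^2\geq\psi(b)-\psi(a)+\psi'(a)(a-b)$. Summing over all arcs, with $a=h(v)$ and $b=h(vs_i)$, gives
\[
\En(h)\geq\sum_v\psi'(h(v))Lh(v)=2(h(w)-\epsilon).
\]
Thus $\En(h)=2h(w)=\lim\En(h_V)$, and the weak convergence is strong.
\end{proof}

\subsection{Spanning forests}
A \emph{rotor configuration} on $W\subseteq\Gamma$ is a function $\sigma:W\to\{1,\ldots,d\}$. The rotor at $v$ points to $vs_{\sigma(v)}$, and $v$ is a \emph{child} of that vertex. We call $\sigma$ a \emph{forest} if its rotors contain no cycle, and write $\F(W)$ for the set of forests. The \emph{future} of $v$ is the path which starts at $v$ and follows the rotors, ending if it reaches a vertex outside $W$. The \emph{past} of $z\in\Gamma$ is the set of vertices whose future contains $z$.

The set $\F(V)$ consists of the spanning trees, oriented to the base vertex, of the graph obtained by collapsing $\Gamma\setminus V$ to a base vertex. Let $\mu_V$ be the uniform measure on it. We use two classical theorems (see \cite{Wil} and \cite[Chapter 4]{LP}).

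The \emph{matrix-tree theorem} states that, for any weights $\kappa(v,i)$, the sum over $\F(V)$ of $\prod_v\kappa(v,\sigma(v))$ is the determinant of the operator $h\mapsto\sum_i\kappa(v,i)(h(v)-h(vs_i))$ on functions on $V$, extended by zero. By Cramer's rule,
\begin{equation}\label{eq:cramer}
|\F(V\setminus\{z\})|=g_V(z,z)\,|\F(V)|\leq g(o,o)\,|\F(V)|\qquad(z\in V).
\end{equation}

For \emph{Wilson's theorem}, place at each vertex an infinite stack of independent uniform rotors. Whenever the top rotors contain a cycle inside $V$, discard the rotors of that cycle. This process terminates almost surely, the number of rotors discarded at each vertex does not depend on the choices made, and the final configuration on $V$ has law $\mu_V$. The future of $v$ in it is the loop erasure of the random walk that starts at $v$, reads its steps from the stacks, and stops on leaving $V$.

Apply this to $V\setminus Z$, with $Z$ fixed. The number of rotors discarded at $v$ increases with $V$. It is at most the total number of returns to $v$ of the walk just described, which is finite by Lemma \ref{lem:green}. So $\mu_{V\setminus Z}$ converges weakly to a measure $\mu^Z$ on $\F(\Gamma\setminus Z)$, and
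\begin{equation}\label{eq:future}
\mu^Z(w\text{ lies on the future of }v)\leq d\,g(v,w).
\end{equation}
The measure $\mu=\mu^\emptyset$ is the \emph{wired uniform spanning forest}. The construction presents it as the image of independent identically distributed stacks under an equivariant map. Thus it is a factor of a Bernoulli shift, and in particular it is $\Gamma$-invariant and ergodic.

\section{Cycles and pasts}\label{sec:pasts}

Our goal in this section is to show that all pasts are finite. We begin with a substitute for strong connectivity.

\begin{Lemma}\label{lem:reach}
Let $I\subseteq\Gamma$ be a random set with $\Gamma$-invariant law. Almost surely, if $I$ is nonempty then every vertex can be reached from $I$ by a path in $G$.
\end{Lemma}

\begin{proof}
Let $R$ be the set of reachable vertices. The event $v\in R$ is contained in the event $vs_i\in R$, and they have the same probability. So they agree almost surely, and the $s_i$ generate $\Gamma$.
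\end{proof}

The next lemma lets us move finitely many rotors. Arguments of this kind were used by Hutchcroft \cite{Hut} in the undirected case.

\begin{Lemma}\label{lem:surgery}
Let $\mathcal B\subseteq\F(\Gamma)$ be a Borel set with $\mu(\mathcal B)=0$. For $\mu^Z$-almost every $\tau$, no element of $\mathcal B$ agrees with $\tau$ outside a finite set.
\end{Lemma}

\begin{proof}
Fix a nonempty $K\supseteq Z$. Restriction from $\F(V\setminus Z)$ to $\F(V\setminus K)$ is at most $d^{|K|}$-to-one. By \eqref{eq:cramer}, the image of $\mu_{V\setminus Z}$ is therefore at most a constant times $\mu_{V\setminus K}$, uniformly in $V$. The same holds for $\mu^Z$ and $\mu^K$. So it suffices to prove $\nu(\mathcal B)=0$, where $\nu$ is the product of $\mu^K$ with the uniform measure on rotor configurations on $K$.

Define $\nu_V$ in the same way from $\mu_{V\setminus K}$. Conditioned on $\F(V)$, it is $\mu_V$. Let $\mathcal C_n$ be the cylinder event that no cycle of length at most $n$ meets $K$. If $\mathcal C_n$ occurs under $\nu_V$ and there is a cycle, then the future of some vertex $y\in\bigcup_iKs_i$ first meets $K$ after at least $n/|K|-1$ steps. By Wilson's theorem, this has probability at most
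\[
\epsilon_n=\sum_y\mathbf P_y\big(n/|K|-1\leq T_K<\infty\big),
\]
where $T_K$ is the hitting time of $K$ by the random walk. For any cylinder event $\mathcal D$ we obtain
\[
\nu(\mathcal D\cap\F(\Gamma))\leq\lim_V\nu_V(\mathcal D\cap\mathcal C_n)\leq\mu(\mathcal D)+\epsilon_n .
\]
Since $\epsilon_n\to0$, the restriction of $\nu$ to $\F(\Gamma)$ is at most $\mu$.
\end{proof}

\begin{Proposition}\label{prop:past}
The past of a vertex $z$ is almost surely finite, both under $\mu$ and under $\mu^{\{z\}}$.
\end{Proposition}

\begin{proof}
Under $\mu$, let $I$ be the set of vertices with infinite past. A vertex lies in $I$ exactly when it has a child in $I$. By invariance, the expected number of children of $o$ in $I$ is
\[
\sum_i\mu\big(s_i^{-1}\in I,\ \sigma(s_i^{-1})=i\big)=\mu(o\in I).
\]
So almost surely no vertex has two children in $I$, and $I$ is a disjoint union of bi-infinite paths of rotors. Call these paths \emph{lines}.

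Suppose that a vertex $y$ can be reached in $G$ from two different lines, by paths $P_1$ and $P_2$. Let $Q$ be the future of $y$. At each vertex of $P_1\cup P_2$ not on $Q$, turn the rotor to an arc of $P_1\cup P_2$ that decreases the distance to $y$ in that subgraph. All these vertices now lead to $Q$, so the result is a forest. It contains two bi-infinite paths which begin along the two lines and end along $Q$. The vertex where they merge has two children with infinite past. By Lemma \ref{lem:surgery}, this situation has probability zero.

By Lemma \ref{lem:reach}, if $I\neq\emptyset$ then each vertex is reachable from exactly one line. This line is the same for the two ends of an arc, so there is only one line. Of any two vertices of $I$, one is then on the future of the other. For distinct $v_1,\ldots,v_n$, inclusion--exclusion and \eqref{eq:future} give
\[
1\geq n\,\mu(o\in I)-\sum_{j\neq k}d\,g(v_j,v_k).
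\]
Taking the $v_j$ far apart and $n$ large shows that $\mu(o\in I)=0$.

Now let $P$ be the past of $z$ under $\mu^{\{z\}}$. Infinitely many vertices are reachable from $z$, because a finite set closed under right multiplication by the $s_i$ is also closed under their inverses. By \eqref{eq:future}, almost surely one of them is not in $P$. Choose a shortest path from $z$ to a vertex $y\notin P$, and point the rotors along it. The future of $y$ avoids $P$, so we obtain a forest on $\Gamma$ in which the past of $y$ contains $P$. By Lemma \ref{lem:surgery} and the first part, $P$ is finite.
\end{proof}

In particular, on an undirected Cayley graph the future of $v$ is the only infinite simple path from $v$ in the unoriented forest. So the oriented and unoriented versions of $\mu$ carry the same information.

\section{Divisors and the harmonic model}\label{sec:divisors}

Let $\Div(G)$ be the group of finitely supported functions $\Gamma\to\Z$. The \emph{Picard group} and the \emph{harmonic model} are
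\[
\Pic(G)=\Div(G)/\Delta\Div(G),\qquad X=\{x\in\TT^\Gamma:\Delta x=0\}.
\]
There is no degree condition, since chips may be exchanged with the base vertex at infinity. We write $m_X$ for the Haar probability measure of $X$. The following standard fact (compare \cite{BL}) says that $X$ is a completion of $\Pic(G)$.

\begin{Lemma}\label{lem:dense}
The assignment $\delta_v\mapsto g(v,\cdot)\bmod1$ embeds $\Pic(G)$ as a dense subgroup of $X$.
\end{Lemma}

\begin{proof}
For $D\in\Div(G)$, the function $u=\sum_vD(v)g(v,\cdot)$ vanishes at infinity and satisfies $\Delta u=D$. If it is integer valued, then it is finitely supported, so $D\in\Delta\Div(G)$. Conversely, if $D=\Delta u'$ with $u'\in\Div(G)$, then $u=u'$.

Every character of $X$ has the form $x\mapsto\sum_wf(w)x(w)$ with $f\in\Div(G)$. If it vanishes on all the $g(v,\cdot)$, then $h=\sum_wf(w)g(\cdot,w)$ is integer valued, hence finitely supported. Since $f=Lh$, the character is $x\mapsto\sum_vh(v)\Delta x(v)=0$.
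\end{proof}

To attach a divisor to a rotor configuration, we keep track of how far each rotor has turned. A \emph{height function} is a function $N:\Gamma\to\Z$. Its rotor at $v$ points to $vs_{N(v)}$, and $N$ is \emph{acyclic} if these rotors form a forest. We regard a rotor configuration as a height function, extended by zero if necessary. For $1\leq i\leq d$ put $c_i(k)=\lfloor(k-i)/d\rfloor+1$. Thus $c_i(k)-c_i(k-1)$ is $1$ if $k\equiv i\pmod d$ and $0$ otherwise, and $c_i(k)=\mathbf 1_{k\geq i}$ for $0\leq k\leq d$. The \emph{outflow} of $N$ is
\[
\partial N(v)=\sum_{i=1}^d\Big(c_i\big(N(v)\big)-c_i\big(N(vs_i^{-1})\big)\Big).
\]
Raising $N(v)$ from $k-1$ to $k$ adds $\delta_v-\delta_{vs_k}$ to $\partial N$. Writing $\vee$ and $\wedge$ for the pointwise maximum and minimum, we have
\begin{gather}
\partial(N+du)=\partial N+\Delta u\qquad(u:\Gamma\to\Z),\label{eq:turn}\\
\partial(N\vee N')+\partial(N\wedge N')=\partial N+\partial N',\label{eq:modular}\\
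N\leq N'\text{ and }N(z)=N'(z)\quad\Longrightarrow\quad\partial N(z)\geq\partial N'(z).\label{eq:mono}
\end{gather}

The series \eqref{eq:phi} is a regularization of $\Delta^{-1}\partial\sigma$. It need not converge absolutely, so we need a variance bound. The following one is a directed form of the transfer current calculation of \cite{BP}.

\begin{Lemma}\label{lem:variance}
For any functions $F_v:\{1,\ldots,d\}\to\R$,
\[
\Var_{\mu_V}\Big(\sum_{v\in V}F_v(\sigma(v))\Big)\leq3g(o,o)\sum_{v\in V}\|F_v\|^2,
\]
where $\|F_v\|^2=\sum_iF_v(i)^2$.
\end{Lemma}

\begin{proof}
Apply the matrix-tree theorem with weights $e^{tF_v(i)}$, and call the operator $L_t$. The inverse of $L_0$ is $g_V$, so the variance is
\[
\frac{d^2}{dt^2}\Big|_{t=0}\log\det L_t=\tr(L_0''g_V)-\tr\big((L_0'g_V)^2\big).
\]
Put $J_i(v,w)=g_V(v,w)-g_V(vs_i,w)$ and $J(v,w)=(\sum_iJ_i(v,w)^2)^{1/2}$. The first trace is $\sum_{v,i}F_v(i)^2J_i(v,v)\leq g(o,o)\sum_v\|F_v\|^2$. The $(v,w)$ entry of $L_0'g_V$ is $\sum_iF_v(i)J_i(v,w)$. By Cauchy--Schwarz, the second trace has absolute value at most
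\[
\sum_{v,w}\|F_w\|J(v,w)\cdot\|F_v\|J(w,v)\leq\sum_w\|F_w\|^2\sum_vJ(v,w)^2 .
\]
Finally, $\sum_vJ(v,w)^2\leq2g(o,o)$ by \eqref{eq:energy}.
\end{proof}

Let $\varphi^K(\sigma)$ be the part of \eqref{eq:phi} with $v\in K$. For $\sigma\in\F(V)$, define
\begin{equation}\label{eq:phiV}
\varphi_V(\sigma)=\sum_{z\in V}\big(\partial\sigma(z)-\Ex_{\mu_V}\partial\sigma(z)\big)\,g_V(z,\cdot).
\end{equation}
After summation by parts, this is \eqref{eq:phi} with $\Gamma$, $\mu$ and $g$ replaced by $V$, $\mu_V$ and $g_V$.

\begin{Proposition}\label{prop:phi}
For each $w$, the functions $\varphi^K(\sigma)(w)$ converge in $L^2(\mu)$. The limit $\varphi$ is $\Gamma$-equivariant and satisfies $\Delta\varphi(\sigma)=\partial\sigma$ almost surely, so $\Phi=\varphi\bmod1$ takes values in $X$. Moreover
\begin{equation}\label{eq:approx}
\lim_K\,\limsup_V\big\|\varphi_V(\sigma)(w)-\varphi^K(\sigma)(w)\big\|_{L^2(\mu_V)}=0 .
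\end{equation}
\end{Proposition}

\begin{proof}
The term of \eqref{eq:phi} indexed by $v$ is $F_v(\sigma(v))$ minus its mean, where $F_v(j)=\sum_{i\leq j}(g(v,w)-g(vs_i,w))$. We have $\sum_v\|F_v\|^2\leq d^2\En(g(\cdot,w))<\infty$. Lemma \ref{lem:variance} holds for finite sums under $\mu$, by weak convergence. So the series converges unconditionally in $L^2$, and its sum is equivariant. If $K$ contains $w$ and all the $ws_i^{-1}$, then $\Delta\varphi^K(\sigma)(w)=\partial\sigma(w)$, because $\Delta g(v,\cdot)=\delta_v$ and the constants $p_i$ cancel.

The terms of $\varphi_V(\sigma)(w)$ with $v\in K$ converge uniformly to those of $\varphi^K(\sigma)(w)$. The sum of the others has mean zero. By Lemma \ref{lem:variance} and the convergence in energy in Lemma \ref{lem:green}, the upper limit of its variance is at most $3g(o,o)\sum_{v\notin K}\|F_v\|^2$. This proves \eqref{eq:approx}.
\end{proof}

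\section{The rotor-routing torsor}\label{sec:rotor}

\subsection{Rotor walks}
Let $N$ be a height function and place a chip at $v$. In one step of the \emph{rotor walk}, the height at the position of the chip increases by $1$ and the chip follows the new rotor. If the chip is at $z$ after $t$ steps, the current height function $N_t$ satisfies
\begin{equation}\label{eq:walk}
\partial N_t=\partial N+\delta_v-\delta_z .
\end{equation}
The chip leaves every finite set $V$, since otherwise the vertices visited infinitely often would form a finite set with no outgoing arc. Let $A_v^VN$ be the height function at the moment it first leaves $V$. We use the following fact about finite graphs, which underlies the rotor-routing torsor.

\begin{Lemma}[{\cite[Lemma 3.10]{HLMPPW}}]\label{lem:finite}
For $v\in V$, the map $a_v^V:\sigma\mapsto A_v^V\sigma\bmod d$ is a permutation of $\F(V)$.
\end{Lemma}

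The walk is \emph{transient} if it visits each vertex finitely often. In that case $A_vN=\lim_tN_t=\lim_VA_v^VN$ exists, and $\partial A_vN=\partial N+\delta_v$. The next lemma is the usual least action principle.

\begin{Lemma}\label{lem:least}
If $Y\geq N$ and $\partial Y=\partial N+\delta_v$, then the walk from $v$ is transient and $A_vN\leq Y$.
\end{Lemma}

\begin{proof}
Suppose that $N_t\leq Y$ and that the chip is at $z$. By \eqref{eq:walk}, $\partial N_t(z)<\partial Y(z)$. By \eqref{eq:mono}, $N_t(z)<Y(z)$. Hence $N_{t+1}\leq Y$.
\end{proof}

We also need an exact comparison between the walks started at the two ends of an arc.

\begin{Lemma}\label{lem:shift}
Let $N$ be acyclic, let $k\in\Z$, and put $y=vs_k$. If the walks from $v$ and $y$ are transient, then
\[
A_yN(v)\geq k\quad\Longleftrightarrow\quad A_vN(v)\geq k+1 .
\]
\end{Lemma}

\begin{proof}
It suffices to prove this for $P=A^V_yN$ and $Q=A^V_vN$, where $v,y\in V$. These functions agree off $V$, they have no cycle in $V$ by Lemma \ref{lem:finite}, and $\partial Q-\partial P=\delta_v-\delta_y$ on $V$.

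We use the following count. Let $H$ and $H'$ be height functions that agree off $V$, and let $W=\{H>H'\}$. Call $(w,j)$ an \emph{exit} if $H'(w)<j\leq H(w)$. By the definition of $\partial$, the number of exits with $ws_j\notin W$ is at most $\sum_W(\partial H-\partial H')$. If $W\neq\emptyset$ and $H$ has no cycle in $V$, then some exit of the form $(w,H(w))$ leaves $W$.

Suppose that $P(v)<k$ and $Q(v)\geq k+1$. Take $(H,H')=(Q,P)$, so that $v\in W$. The sum is $1$ if $y\notin W$ and $0$ otherwise. So no exit other than $(v,k)$ leaves $W$. This is impossible, as $k\neq Q(v)$.

Suppose that $P(v)\geq k\geq Q(v)$. If $P(v)>Q(v)$, take $(H,H')=(P,Q)$. Otherwise $P(v)=Q(v)=k$, and we take $(H,H')=(P,Q-\delta_v)$, for which $\partial H=\partial H'$ on $V$. In both cases $v\in W$ and the sum is at most $0$, which is again impossible.
\end{proof}

\subsection{The base vertex at infinity}
If the walk from $v$ in a forest $\sigma\in\F(\Gamma)$ is transient, put $U_v(\sigma)=A_v\sigma-\sigma$, and let $a_v\sigma$ be the rotor configuration $A_v\sigma\bmod d$. Define also
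\[
\zeta(\sigma)=\sigma-d\,\varphi(\sigma):\Gamma\to\R .
\]

\begin{Proposition}\label{prop:action}
For $\mu$-almost every $\sigma$, the rotor walk from $v$ is transient. The map $a_v$ preserves $\mu$, and almost surely
\begin{equation}\label{eq:cocycle}
\zeta(a_v\sigma)=\zeta(\sigma)+U_v(\sigma)-d\,g(v,\cdot).
\end{equation}
In particular, $\Phi(a_v\sigma)=\Phi(\sigma)+g(v,\cdot)\bmod1$.
\end{Proposition}

\begin{proof}
Let $v,z\in K\subseteq V$. Let $\mathcal R_V\subseteq\F(V)$ be the event that the walk from $v$, before leaving $V$, visits $z$ after having left $K$. For $\sigma\in\mathcal R_V$, let $\tau$ be the rotor configuration at the first such visit. Continuing the walk from $z$ recovers $a_v^V\sigma$ from $\tau$, so $\sigma\mapsto\tau$ is injective by Lemma \ref{lem:finite}.

In $\tau$, the rotor at a visited vertex other than $z$ points to a vertex whose latest visit is more recent. So every visited vertex leads to $z$. The other rotors have not moved. Thus $\tau$ restricts to a forest on $V\setminus\{z\}$ in which the past of $z$ is not contained in $K$. By \eqref{eq:cramer},
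\[
\limsup_V\mu_V(\mathcal R_V)\leq d\,g(o,o)\,\mu^{\{z\}}(\text{the past of $z$ is not contained in }K),
\]
the last event being a cylinder event. By Proposition \ref{prop:past}, the right side tends to $0$ as $K$ grows. The corresponding event $\mathcal R\subseteq\F(\Gamma)$ is an increasing union of cylinder events, each of which implies $\mathcal R_V$ for large $V$. So $\mu(\mathcal R)$ obeys the same bound, and the walk is almost surely transient.

Put $U_v^V(\sigma)=A_v^V\sigma-\sigma$. Outside $\mathcal R_V$ and $\mathcal R$ respectively, $U_v^V(\sigma)(z)$ and $U_v(\sigma)(z)$ equal $U_v^K(\sigma)(z)$, which depends only on $\sigma|_K$. Hence the finite-dimensional distributions of $(\sigma,U_v^V(\sigma))$ under $\mu_V$ converge to those of $(\sigma,U_v(\sigma))$ under $\mu$. Since $a_v^V$ preserves $\mu_V$, the map $a_v$ preserves $\mu$.

For $\sigma\in\F(V)$, write $A_v^V\sigma=a_v^V\sigma+du$ with $u$ supported in $V$. By \eqref{eq:turn} and \eqref{eq:walk}, $\partial(a_v^V\sigma)=\partial\sigma+\delta_v-\Delta u$ on $V$. By \eqref{eq:phiV},
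\[
\varphi_V(a_v^V\sigma)=\varphi_V(\sigma)+g_V(v,\cdot)-u,\qquad du=\sigma+U_v^V(\sigma)-a_v^V\sigma .
\]
Evaluate at a vertex and replace $\varphi_V$ by the cylinder function $\varphi^K$ on both sides. By \eqref{eq:approx} and Lemma \ref{lem:finite}, the error is small in $L^2(\mu_V)$. Letting first $V$ and then $K$ increase to $\Gamma$, we obtain the same identity for $\varphi$, $a_v$, $U_v$ and $g$. This is \eqref{eq:cocycle}, and reducing it modulo $1$ gives the last assertion.
\end{proof}

\begin{Corollary}\label{cor:haar}
The map $\Phi$ sends $\mu$ to $m_X$.
\end{Corollary}

\begin{proof}
By Proposition \ref{prop:action}, $\Phi_*\mu$ is invariant under translation by each $g(v,\cdot)$. These elements generate a dense subgroup, by Lemma \ref{lem:dense}.
\end{proof}

\section{The isomorphism theorem and anchored vertices}\label{sec:main}

It remains to prove that $\Phi$ is injective on a set of full measure. We take two forests with the same image and show that their heights cannot differ in both directions. Ruling out discrepancies of opposite signs is a strategy from Liggett's work on the exclusion process \cite{Lig}. Here the discrepancies will be moved by the Picard group.

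Disintegrate $\mu=\int\mu_x\,dm_X(x)$ over $\Phi$, and let
\[
\lambda=\int\mu_x\otimes\mu_x\,dm_X(x).
\]
This is a $\Gamma$-invariant measure on pairs $\omega=(\sigma,\sigma')$, with both marginals $\mu$, and it is symmetric in the two coordinates. By Proposition \ref{prop:action} and uniqueness of disintegration, $a_v$ sends $\mu_x$ to $\mu_{x+g(v,\cdot)}$ for almost every $x$. So $\lambda$ is also preserved by each map $a_v\omega=(a_v\sigma,a_v\sigma')$.

A \emph{lift} of $\omega$ is a pair $(N,N')$ of height functions, congruent to $(\sigma,\sigma')$ modulo $d$, such that
\begin{equation}\label{eq:lift}
N'-N=\zeta(\sigma')-\zeta(\sigma).
\end{equation}
Almost surely $u=\varphi(\sigma)-\varphi(\sigma')$ is integer valued, and $(\sigma,\sigma'+du)$ is a lift. Any other lift is obtained by adding the same function $\Gamma\to d\Z$ to both entries, which affects none of the notions below. Since $\Delta u=\partial\sigma-\partial\sigma'$, every lift has $\partial N=\partial N'$. By \eqref{eq:cocycle}, if $(N,N')$ lifts $\omega$ then $(A_vN,A_vN')$ lifts $a_v\omega$.

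\begin{Definition}
A pair $(N,N')$ of acyclic height functions is \emph{balanced} if $N$, $N'$, $N\vee N'$ and $N\wedge N'$ have the same outflow. A vertex $v$ is \emph{positive} if $N'(v)>N(v)$ and \emph{negative} if $N'(v)<N(v)$.
\end{Definition}

\begin{Lemma}\label{lem:balanced}
The lifts of $\lambda$-almost every pair are balanced. In a balanced pair, if $N(v)<k\leq N'(v)$, then $vs_k$ is positive.
\end{Lemma}

\begin{proof}
Put $M=N\vee N'$. At each vertex $M$ agrees with $N$ or with $N'$, so $\partial M\leq\partial N$ by \eqref{eq:mono}. The quantities $b_i(v)=c_i(M(v))-c_i(N(v))$ are equivariant functions of $\omega$. They are bounded by $|N'(v)-N(v)|$, so they are integrable by \eqref{eq:lift}. Hence
\[
\partial M(v)-\partial N(v)=\sum_i\big(b_i(v)-b_i(vs_i^{-1})\big)
\]
has mean zero. Thus $\partial M=\partial N$ almost surely, and \eqref{eq:modular} gives the same for $N\wedge N'$.

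If $N(v)<k\leq N'(v)$ and $z=vs_k$ is not positive, then $M(z)=N(z)$, while the arc from $v$ contributes more inflow at $z$ for $M$ than for $N$. So $\partial M(z)<\partial N(z)$, and the pair is not balanced.
\end{proof}

Routing a chip may erase a negative vertex. We single out those negative vertices which will survive.

\begin{Definition}
A vertex $w$ is \emph{anchored} for a balanced pair $(N,N')$ if there is a height function $Y$ with
\[
N\wedge N'\leq Y\leq N,\qquad\partial Y=\partial N+\delta_w .
\]
\end{Definition}

By Lemma \ref{lem:least}, this says that the rotor walk from $w$ in $N\wedge N'$ never raises a height above $N$. So the condition is measurable, and an anchored vertex is negative.

\begin{Lemma}\label{lem:anchor}
Suppose that $(N,N')$ and $(\widehat N,\widehat N')=(A_yN,A_yN')$ are both defined and balanced.
\begin{enumerate}
\item If $y$ is positive for $(\widehat N,\widehat N')$, then the two pairs have the same anchored vertices, and every negative vertex of $(\widehat N,\widehat N')$ is negative for $(N,N')$.
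\item If $y$ is negative for $(\widehat N,\widehat N')$, then $(N,N')$ has an anchored vertex.
\end{enumerate}
\end{Lemma}

\begin{proof}
Run the rotor walk from $y$ in $N'$, with heights $N'_t$. Put $M_t=N\wedge N'_t$ and $M_\infty=N\wedge\widehat N'$. Call a step \emph{low} if it leaves a vertex at which $N'_t<N$. A low step acts on $M_t$ as a step of the rotor walk, and the other steps do not change $M_t$.

Initially $\partial M_0=\partial N$. Suppose that a low step leaves $w$ at a time when $\partial M_t=\partial N$. As long as the steps remain low, $\partial M_t=\partial N+\delta_w-\delta_z$, where $z$ is the position of the chip. If $z\neq w$, then $M_t(z)<N(z)$ by \eqref{eq:mono}, so the next step is low too. If $z=w$, then $\partial M_t=\partial N$ once more. There are therefore two cases.

\smallskip
\emph{Case 1: such a run of low steps starts at some $w$ and never returns to it.} Then $\partial M_\infty=\partial N+\delta_w$, so $w$ is anchored for $(N,N')$. All but finitely many visited vertices satisfy $\widehat N'\leq N\leq\widehat N$. The future of $y$ in $\widehat N'$ is infinite and consists of visited vertices. If $y$ were positive for $(\widehat N,\widehat N')$, this whole future would be positive, by Lemma \ref{lem:balanced}. So in this case $y$ is not positive for $(\widehat N,\widehat N')$.

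\smallskip
\emph{Case 2: $\partial M_t=\partial N$ for infinitely many $t$.} Then $\partial M_\infty=\partial N$, and \eqref{eq:modular} gives $\partial(N\vee\widehat N')=\partial N+\delta_y$. By Lemma \ref{lem:least},
\[
N\leq\widehat N\leq N\vee\widehat N' .
\]
So a vertex is negative for $(\widehat N,\widehat N')$ exactly when $M_\infty<N$ there, and at such a vertex $\widehat N=N$ and $\widehat N'=M_\infty$. In particular it is negative for $(N,N')$. It cannot be $y$, since $\widehat N(y)>N(y)$.

It also follows, by the substitution $Y\mapsto Y+\widehat N-N$, that $w$ is anchored for $(\widehat N,\widehat N')$ exactly when there is a $Y$ with
\begin{equation}\label{eq:Y}
M_\infty\leq Y\leq N,\qquad\partial Y=\partial N+\delta_w .
\end{equation}
Such a $Y$ shows that $w$ is anchored for $(N,N')$. Conversely, suppose that $M_0\leq Y\leq N$ and $\partial Y=\partial N+\delta_w$. Take $t$ with $\partial M_t=\partial N$. By \eqref{eq:mono}, $\partial(Y\wedge M_t)\geq\partial N=\partial M_0$. But $Y\wedge M_t$ differs from $M_0$ at only finitely many vertices, so $\partial(Y\wedge M_t)-\partial M_0$ has sum zero, and hence vanishes. By \eqref{eq:modular}, $\partial(Y\vee M_t)=\partial N+\delta_w$. Letting $t\to\infty$ shows that $Y\vee M_\infty$ satisfies \eqref{eq:Y}. So in this case the two pairs have the same anchored vertices.

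\smallskip
The hypothesis of (1) excludes Case 1, and that of (2) excludes Case 2.
\end{proof}

We can now move a positive vertex along any path while an anchored vertex stays in place.

\begin{Proposition}\label{prop:order}
For $\lambda$-almost every pair, either $N\leq N'$ or $N\geq N'$.
\end{Proposition}

\begin{proof}
Suppose not. Since each $a_y$ preserves $\lambda$, there is a vertex $y$ such that, with positive probability, $y$ is negative for $a_y\omega$ and some other vertex is positive for $a_y\omega$. On this event $\omega$ has an anchored vertex, by Lemma \ref{lem:anchor}(2). It also has a positive vertex, by Lemma \ref{lem:anchor}(1) with the two coordinates exchanged. By Lemma \ref{lem:reach}, the anchored vertex can be reached from a positive vertex.

So there is a fixed path in $G$, from a vertex $v$ to a vertex $w$, such that with positive probability $v$ is positive and $w$ is anchored. Choose a shortest such path. Its length is not zero, because anchored vertices are negative. For $j\in\Z/d\Z$, let $\mathcal A_j$ be the event that $w$ is anchored and
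\[
N(v)<k\leq N'(v)\quad\text{for some }k\equiv j\pmod d .
\]
At least one $\mathcal A_j$ has positive probability.

We claim that $\lambda(\mathcal A_j)\leq\lambda(\mathcal A_{j+1})$. Put $z=vs_j$, let $(N,N')$ lift $\omega$, and suppose that $a_z\omega\in\mathcal A_j$. Then $A_zN(v)<k\leq A_zN'(v)$ for some $k\equiv j$. By Lemma \ref{lem:balanced}, $z$ is positive for $a_z\omega$. By Lemma \ref{lem:anchor}(1), $w$ is anchored for $\omega$. Next, Lemma \ref{lem:shift}, applied to both $N$ and $N'$, gives
\[
A_vN(v)<k+1\leq A_vN'(v).
\]
So $v$ is positive for $a_v\omega$, and Lemma \ref{lem:anchor}(1) shows that $w$ is anchored for $a_v\omega$. Thus $a_v\omega\in\mathcal A_{j+1}$. The claim follows because $a_z$ and $a_v$ preserve $\lambda$.

Hence every $\mathcal A_j$ has positive probability. Choose $j$ so that $vs_j$ is the second vertex of our path. On $\mathcal A_j$ this vertex is positive, by Lemma \ref{lem:balanced}, and $w$ is anchored. This contradicts the minimality of the path.
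\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In view of Propositions \ref{prop:phi} and \ref{prop:action} and Corollary \ref{cor:haar}, only injectivity remains. The event $\mathcal P=\{N\leq N'\}$ is $\Gamma$-invariant. Since $\mu$ is ergodic, its conditional probability given $\sigma$ is constant, and so is its conditional probability given $\sigma'$. By \eqref{eq:lift},
\[
\Ex_\lambda\big[(N'(v)-N(v))\mathbf 1_{\mathcal P}\big]
=\lambda(\mathcal P)\big(\Ex_\mu\zeta(\sigma')(v)-\Ex_\mu\zeta(\sigma)(v)\big)=0 .
\]
So $N=N'$ almost surely on $\mathcal P$, and likewise on $\{N\geq N'\}$. By Proposition \ref{prop:order}, $\sigma=\sigma'$ almost surely. Thus almost every $\mu_x$ is a point mass, and these points define a measurable inverse of $\Phi$.
\end{proof}

\begin{Corollary}\label{cor:bernoulli}
The action of $\Gamma$ on $(X,m_X)$ is a factor of a Bernoulli shift. If no nonempty product of the $s_i$ is the identity, then it is isomorphic to the Bernoulli shift on $d$ equally likely symbols.
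\end{Corollary}

\begin{proof}
We saw in Section \ref{sec:background} that $\mu$ is a factor of a Bernoulli shift. Under the additional hypothesis $G$ has no cycle, so every rotor configuration is a forest and $\mu$ is the uniform product measure on $\{1,\ldots,d\}^\Gamma$.
\end{proof}

Combining Theorem \ref{thm:main} with Lemma \ref{lem:dense}, we obtain the infinite form of the torsor theorem.

\begin{Corollary}
Up to null sets, the maps $a_v$ are invertible, commute, and define a free ergodic action of $\Pic(G)$ on $(\F(\Gamma),\mu)$. This action is isomorphic to the translation action of $\Pic(G)$ on its completion $X$.
\end{Corollary}

\section{Examples}

We end by illustrating the formula and settling two natural points. The hypothesis on $\Gamma$ cannot simply be dropped, and the torsor at infinity still depends on the ribbon structure.

\begin{Example}
Let $\Gamma$ be free on $a$ and $b$, and take the list $(a,b)$. Then
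\[
X=\{x\in\TT^\Gamma:2x(v)=x(va^{-1})+x(vb^{-1})\text{ for all }v\}.
\]
We have $g(v,w)=2^{-n-1}$ if $v^{-1}w$ is a word of length $n$ in $a$ and $b$ without inverses, and $g(v,w)=0$ otherwise. Theorem \ref{thm:main} says that if $(\epsilon_v)$ are independent uniform signs, then
\[
x(w)=\frac12\sum_v\epsilon_v\big(g(v,w)-g(vb,w)\big)\bmod1
\]
is Haar distributed on $X$ and almost surely determines all the signs.
\end{Example}

\begin{Example}
Let $\Gamma=\Z$, with the list $(1,-1)$. A harmonic function is determined by two consecutive values, so $X\cong\TT^2$. In a forest no two neighbors point at each other, so there are only countably many forests. No measure on them is isomorphic to $m_X$.
\end{Example}

\begin{Example}
Let $\Gamma$ be free on $a$, $b$ and $c$. The lists $(a,b,c)$ and $(a,c,b)$ have the same Cayley graph, forest measure and harmonic model. A rotor walk from $o$ never returns to $o$, so it turns the rotor there exactly once. If this rotor points to $a$ initially, it ends at $b$ for the first list and at $c$ for the second. The two actions of $\Pic(G)$ therefore differ, and the two isomorphisms given by Theorem \ref{thm:main} do not differ by a translation of $X$.
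\end{Example}

\end{document}
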